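\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title{Unitary groups of simple nuclear $C^*$-algebras from Weiss calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the realization problem for the homotopy groups of projective unitary groups of simple nuclear $C^*$-algebras in every finite range of degrees. Any countable abelian groups $G_0,\dots,G_N$ occur as $\pi_0,\dots,\pi_N$ of $PU(A)$ for a simple, separable, unital, nuclear $A$ with the Elliott invariant of the Jiang--Su algebra. More generally, every recursive subhomogeneous algebra of finite dimension embeds in a simple approximately subhomogeneous algebra with the same nonstable $K$-theory up to a prescribed degree, at all matrix levels simultaneously. The bound on the degree cannot be removed from the latter statement. The proof twists point evaluations by a continuous field of Hilbert spaces that implements a homotopy limit from Weiss calculus.
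\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a unital $C^*$-algebra and let $U_r(A)$ be the unitary group of $M_r(A)$ with the norm topology. The groups $\pi_kU_r(A)$ make up the nonstable $K$-theory of $A$, studied by Rieffel \cite{Rie} and Thomsen \cite{Tho}. As $r\to\infty$ they converge to $K_{k+1}(A)$. Every pair of countable abelian groups is the $K$-theory of a simple separable nuclear $C^*$-algebra. The corresponding range problem before stabilization asks which groups occur as $\pi_kU(A)$ for such an algebra.

For well-behaved algebras nothing new appears, because the maps $\pi_kU_r(A)\to K_{k+1}(A)$ are all isomorphisms. This was proved by Rieffel for irrational noncommutative tori \cite{Rie}, by Zhang for purely infinite simple algebras \cite{Zha}, and by Jiang \cite{Jia} for algebras that absorb the Jiang--Su algebra $\mathcal Z$ of \cite{JS}. Villadsen showed that simple nuclear algebras can behave differently. Their stable rank can take any value \cite{Vil1}, and $\pi_0U(A)\to K_1(A)$ need not be surjective \cite{Vil2}. The injectivity of this map is discussed in the problem list \cite{STW}.

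Villadsen's method uses Euler classes to show that selected obstructions survive in an inductive limit. To prescribe a homotopy group, however, one has to keep every old class and create no new one. In this article we give a construction that does both. Write $PU(A)=U(A)/\T$, and call an inductive limit of subhomogeneous algebras an ASH algebra. Such algebras are nuclear.

\begin{theorem}\label{thm:main}
Let $N\ge1$.
\begin{enumerate}[{\rm(a)}]
\item Let $D$ be a separable recursive subhomogeneous algebra of finite topological dimension. Then $D$ embeds unitally in a simple, separable, infinite dimensional ASH algebra $A$ with a unique tracial state, in such a way that
\[
\pi_kU_r(D)\longrightarrow\pi_kU_r(A)
\]
is an isomorphism for all $r\ge1$ and all $0\le k\le N$.
\item Let $G_0,\dots,G_N$ be countable abelian groups. There is a simple, separable, unital, infinite dimensional ASH algebra $A$ with the Elliott invariant of $\mathcal Z$ such that, for $0\le k\le N$,
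\[
\pi_kPU(A)\cong G_k,\qquad \pi_kU(A)\cong G_k\oplus\pi_k\T .
\]
\item Statement {\rm(a)} is false for $N=\infty$, already for $D=\C$.
\end{enumerate}
\end{theorem}

For $D=\C$, part (a) gives a simple infinite dimensional algebra $A$ such that every $U_r(A)$ has the homotopy groups of the compact Lie group $U(r)$ up to degree $N$. Part (b) shows that, in a finite range, no form of Bott periodicity holds for unitary groups of simple nuclear algebras. We claim no priority for the mere failure of $K_1$-injectivity, which is contained in (b). The point is that the groups are determined exactly. We do not know whether an infinite sequence $(G_k)$ can be prescribed in (b). Part (c) concerns all matrix levels at once and does not decide this.

The usual way to make an inductive limit simple is to add point evaluations to the connecting maps, as in \cite{Goo}. This destroys nonstable classes. Villadsen's remedy is to tensor the point evaluations with line bundles. We tensor them instead with a field of Hilbert spaces of varying dimension, namely $y\mapsto\ran y$ over the space of density matrices on $\C^n$. It is a finite dimensional relative of the field without nowhere vanishing sections found by Dixmier and Douady \cite{DD}. Three properties make it useful:
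\begin{itemize}
\item all its fibers are nonzero, so twisted point evaluations still force simplicity;
\item the resulting unitary groups are the homotopy limits that define polynomial functors in the calculus of Weiss \cite{Wei} (Lemma~\ref{lem:sections});
\item for large $n$ these homotopy limits leave the homotopy groups unchanged in a long range (Theorem~\ref{thm:J}).
\end{itemize}
The jumps in dimension produce an extra matrix quotient. We cancel its contribution with a building block of the kind introduced by Razak \cite{Raz}.

\section{Preliminaries}

\subsection{Connectivity of $*$-homomorphisms}
For any $C^*$-algebra $B$, let $B^+$ be $B$ with a new unit adjoined. Let $U(B)$ be the group of unitaries $u\in B^+$ with $u-1\in B$, and put $U_r(B)=U(M_r(B))$. For unital $B$ this agrees with the usual unitary group. It is functorial for all $*$-homomorphisms. We use the following standard facts, see \cite{Tho}.
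\begin{enumerate}[(U1)]
\item A surjection $B\to C$ induces a Serre fibration $U(B)\to U(C)$. Hence $U$ takes a pullback with one surjective leg to a homotopy pullback.
\item For a split extension $0\to I\to B\to Q\to0$, multiplication gives a homeomorphism $U(I)\times U(Q)\to U(B)$. It is natural for maps of split extensions.
\item The functors $\pi_kU$ commute with inductive limits, and
\[
\varinjlim_r\pi_kU_r(B)=\pi_kU(\K\otimes B)=K_{k+1}(B).
\]
\end{enumerate}

A map of spaces is \emph{$c$-connected} if all its homotopy fibers are $(c-1)$-connected. For a homomorphism of topological groups, this means that it is bijective on $\pi_k$ for $k<c$ and surjective on $\pi_c$. The inclusion $U(a)\to U(b)$ is $2a$-connected. Passing to homotopy fibers gives the following rule.
\begin{enumerate}
\item[(P)] Suppose that a map between two diagrams of the form $X_1\to X_0\leftarrow X_2$ is $c$-connected on $X_1$ and $X_2$, and $(c+1)$-connected on $X_0$. Then it is $c$-connected on homotopy pullbacks.
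\end{enumerate}

\begin{definition}
A $*$-homomorphism $\varphi\colon B\to C$ is \emph{$c$-connected} if $U_r(B)\to U_r(C)$ is $c$-connected for every $r\ge1$.
\end{definition}

Composites of $c$-connected homomorphisms are $c$-connected. By (U3), a $2$-connected homomorphism induces isomorphisms on $K_0$ and $K_1$.

\subsection{The defect of a nuclear $C^*$-algebra}
We need to measure how much connectivity is lost under a tensor product.

\begin{definition}
The \emph{defect} $\delta(D)$ of a nuclear $C^*$-algebra $D$ is the least integer $\delta\ge0$ such that $\id_D\otimes\varphi$ is $(c-\delta)$-connected for every $c$ and every $c$-connected $*$-homomorphism $\varphi$. If there is no such integer, we put $\delta(D)=\infty$.
\end{definition}

\begin{lemma}\label{lem:defect}
The following hold for nuclear $C^*$-algebras.
\begin{enumerate}[{\rm(i)}]
\item $\delta(M_k)=0$ and $\delta(D_1\otimes D_2)\le\delta(D_1)+\delta(D_2)$.
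\item If $D=D_1\times_{D_0}D_2$ is a pullback with one surjective leg, then
$\delta(D)\le\max\{\delta(D_1),\delta(D_2),\delta(D_0)+1\}$.
\item If $D$ is a split extension of $Q$ by $I$, then $\delta(D)\le\max\{\delta(I),\delta(Q)\}$.
\item $\delta(\varinjlim D_i)\le\sup_i\delta(D_i)$.
\item $\delta(C(X))\le\dim X$ for a nonempty compact metrizable space $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the definition. By nuclearity, the pullbacks, extensions and limits in question are preserved by tensoring with any $C^*$-algebra. Thus (ii) follows from (U1) and (P), (iii) from (U2), and (iv) from (U3).

For (v), note that $U_r(C(X)\otimes B)=\Map(X,U_r(B))$. If $X$ is a finite complex, then $\Map(X,-)$ lowers the connectivity of maps by at most $\dim X$. In general, Freudenthal's theorem writes $X$ as an inverse limit of finite complexes of dimension at most $\dim X$, and (iv) applies.
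\end{proof}

A \emph{recursive subhomogeneous algebra} \cite{Phi} is obtained from an algebra $C(X_0,M_{n_0})$ by finitely many pullbacks
\[
D_i=D_{i-1}\times_{C(X_i',M_{n_i})}C(X_i,M_{n_i}).
\]
Here $X_i'\subset X_i$ is closed, the first leg is unital and the second is restriction. In the separable case of finite topological dimension, the $X_i$ can be taken compact, metrizable and finite dimensional. By Lemma~\ref{lem:defect}, such an algebra has finite defect.

\section{Weiss calculus over a space of density matrices}

Fix $n\ge2$. Put $W=\C^n$ and
\[
Y=\{y\in\End(W): y\ge0,\ \operatorname{Tr}y=1\}.
\]
This is a compact convex set. In this section a \emph{functor} $F$ is a continuous functor from finite dimensional Hilbert spaces and linear isometries to pointed spaces, unless another domain is named.

\subsection{The homotopy limit over nonzero subspaces}
For a nonempty subset $S=\{\ell_0<\dots<\ell_k\}$ of $\{1,\dots,n\}$, let $\Fl_S$ be the manifold of flags $L_0\subset\dots\subset L_k\subset W$ with $\dim L_i=\ell_i$. Let $\Delta^S$ be the simplex with vertex set $S$. The spaces $F(L_k)$ form a fiber bundle over $\Fl_S\times\Delta^S$.

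\begin{definition}
The space $\tau F=\holim_{0\ne L\subset W}F(L)$ consists of the families $(s_S)$ of continuous sections of these bundles that are compatible on faces. This means that for $S'\subset S$ and $t\in\Delta^{S'}$, the point $s_S(L_\bullet,t)$ is the image of $s_{S'}(L_\bullet|_{S'},t)$.
\end{definition}

In the notation of \cite{Wei,Tag} this is $\tau_{n-1}F(0)$. There is a canonical map $F(0)\to\tau F$. Being a homotopy limit, $\tau$ preserves weak equivalences and homotopy fiber sequences. The next lemma is the dimension count from \cite{WeiE}.

\begin{lemma}\label{lem:count}
Let $p\colon F\to G$ be a natural transformation such that $p(L)$ is $c_\ell$-connected whenever $\dim L=\ell$. Then $\tau p$ is $c$-connected, where
\[
c=\min_{1\le\ell\le n}\bigl(c_\ell-2n\ell+\ell^2+1\bigr).
\]
In particular, $\tau$ lowers connectivity by at most $n^2-1$.
\end{lemma}

\begin{proof}
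Choose the sections $s_S$ one at a time, in order of increasing $|S|$. This exhibits $\tau F$ as the top of a finite tower of fibrations. The fibers are spaces of sections over $\Fl_S\times\Delta^S$ with prescribed values on $\Fl_S\times\partial\Delta^S$. If $\ell=\max S$, then
\[
\dim(\Fl_S\times\Delta^S)\le 2\ell(n-\ell)+(\ell^2-\ell)+(\ell-1)=2n\ell-\ell^2-1 .
\]
By obstruction theory, $p$ is $c$-connected on all these fibers, and hence on the total spaces.
\end{proof}

\begin{lemma}\label{lem:sections}
Suppose that $F(L)\to F(W)$ is a closed embedding for every $L\subset W$. Then
\[
\tau F\cong\{f\in\Map(Y,F(W)): f(y)\in F(\ran y)\text{ for all }y\in Y\}.
\]
Under this identification, $F(0)\to\tau F$ is the inclusion of constant maps.
\end{lemma}

\begin{proof}
Let $p_L$ be the projection onto $L$. Consider the map
\[
\coprod_S\Fl_S\times\Delta^S\to Y,\qquad (L_\bullet,t)\mapsto\sum_i\frac{t_i}{\ell_i}\,p_{L_i}.
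\]
By the spectral theorem it is onto and makes exactly the face identifications. It is a quotient map by compactness. If $t$ lies in the interior of $\Delta^S$, the image of $(L_\bullet,t)$ has range $L_k$. The claim follows.
\end{proof}

\subsection{Spheres and unitary groups}
We use two results from functor calculus. The first says that homogeneous functors of degree $q$ are polynomial of every degree at least $q$. It is due to Weiss \cite[Section~5]{Wei}, and the unitary version is in \cite{Tag}.

\begin{theorem}[Weiss]\label{thm:weiss}
Let $q<n$, let $\Theta$ be a spectrum with an action of $U(q)$, and let
\[
F(L)=\Omega^\infty\bigl[(\Theta\wedge S^{\C^q\otimes L})_{hU(q)}\bigr].
\]
Then $F(0)\to\tau F$ is a weak equivalence.
\end{theorem}

The second describes the Taylor tower of the identity functor \cite{GooII,GooIII}.

\begin{theorem}[Goodwillie]\label{thm:goodwillie}
There is a tower of homotopy functors $P_j$ on pointed spaces, under the identity functor and with $P_0\simeq *$, that has the following properties.
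\begin{enumerate}[{\rm(i)}]
\item If $X$ is $\kappa$-connected with $\kappa\ge1$, then $X\to P_jX$ is $((j+1)\kappa+1)$-connected.
\item For each $j\ge1$ there are a spectrum $\Theta_j$ with a $\Sigma_j$-action and a natural homotopy fiber sequence
\[
P_jX\to P_{j-1}X\to\Omega^\infty\bigl[(\Theta_j\wedge X^{\wedge j})_{h\Sigma_j}\bigr].
\]
\end{enumerate}
\end{theorem}

As usual, we take continuous models for these functors. The two calculi are compared in \cite{BE}, and convergence estimates of the following kind appear in \cite{Tag}. What we need is the dependence on the multiplicity $m$.

\begin{lemma}\label{lem:estimate}
Let $V$ be a Hilbert space of finite dimension $v\ge1$ and let $m\ge1$. Put $c=2v\lceil n/m\rceil$ and
\[
S_V(L)=S(V\oplus\C\oplus(\C^m\otimes L)),\qquad F_V(L)=U(V\oplus(\C^m\otimes L)).
\]
Here $S(-)$ is the unit sphere, pointed by $1\in\C$. Then
\begin{enumerate}[{\rm(i)}]
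\item $S_V(0)\to\tau S_V$ is $(c+1)$-connected;
\item $F_V(0)\to\tau F_V$ is $c$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $j=\lceil n/m\rceil-1$, so that $jm<n\le(j+1)m$. Let $G=P_j\circ S_V$.

We first show that $G(0)\to\tau G$ is a weak equivalence. Stereographic projection gives a natural identification $S_V(L)\cong S^{\R\oplus V}\wedge S^{\C^m\otimes L}$. For $1\le i\le j$ it follows that
\[
(\Theta_i\wedge S_V(L)^{\wedge i})_{h\Sigma_i}\simeq(\Theta_i'\wedge S^{\C^{im}\otimes L})_{hU(im)},
\]
where $\Theta_i'$ is induced from $\Theta_i\wedge(S^{\R\oplus V})^{\wedge i}$ along the block permutations $\Sigma_i\subset U(im)$. Since $im<n$, Theorem~\ref{thm:weiss} applies to the infinite loop spaces of these spectra. The assertion now follows by induction along the fiber sequences of Theorem~\ref{thm:goodwillie}(ii).

If $\dim L=\ell$, the sphere $S_V(L)$ is $(2v+2m\ell)$-connected. The connectivity of $S_V(L)\to G(L)$ is therefore at least
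\[
(j+1)(2v+2m\ell)+1\ \ge\ c+2n\ell+1 .
\]
So $S_V(0)\to G(0)$ is $(c+1)$-connected, and $\tau S_V\to\tau G$ is $(c+3)$-connected by Lemma~\ref{lem:count}. The composite $S_V(0)\to\tau S_V\to\tau G$ equals the composite through $G(0)$, so it is $(c+1)$-connected. Hence its first map is $(c+1)$-connected.

(ii) Put $V_a=V\oplus\C^a$. We show by downward induction on $a$ that $F_{V_a}(0)\to\tau F_{V_a}$ is $c$-connected.

The map from the constant functor $U(V_a)$ to $F_{V_a}$ is objectwise $2(v+a)$-connected. By Lemma~\ref{lem:sections}, applying $\tau$ to the constant functor gives $\Map(Y,U(V_a))\simeq U(V_a)$. Lemma~\ref{lem:count} therefore proves the claim for all large $a$.

For the inductive step, use the natural fibration
\[
F_{V_a}\to F_{V_{a+1}}\to S_{V_a}.
\]
The map $S_{V_a}(0)\to\tau S_{V_a}$ is $(c+1)$-connected by (i) applied to $V_a$. By (P), the claim for $a+1$ implies the claim for $a$.
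\end{proof}

\subsection{The algebras $J_{d,n}$}
For $d\ge1$ put $H=\C\oplus(\C^d\otimes W)$. Let $e\in\End(H)$ be the projection onto the first summand. For $y\in Y$, let $p_y$ be the projection onto $\C\oplus(\C^d\otimes\ran y)$.

\begin{definition}
Let
\[
J_{d,n}=\{f\in C(Y,\End(H)): f(y)=p_yf(y)p_y\text{ for all }y\in Y\},
\]
and let $\eta\colon\C\to J_{d,n}$ be given by $\eta(\lambda)=\lambda e$.
\end{definition}

\begin{theorem}\label{thm:J}
We have $\delta(J_{d,n})\le n^2-1$. The homomorphism $\eta$ is $c$-connected whenever $cd\le2n$.
\end{theorem}

\begin{proof}
Put $g(y)=1\oplus(1\otimes y)$ and let $B$ be a $C^*$-algebra. Suppose that $f\in C(Y,\End(H)\otimes B)$ satisfies $f(y)=p_yf(y)p_y$ for all $y$. The continuous functions $y\mapsto\|f(y)^*(1-g(y)^{1/k})f(y)\|$ decrease to $0$ as $k\to\infty$, uniformly by Dini's theorem. The same holds for $f^*$. Hence such $f$ are exactly the elements of the closure of $g\,C(Y,\End(H)\otimes B)\,g$, and this closure is $J_{d,n}\otimes B$.

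Lemma~\ref{lem:sections} now gives, naturally in $B$,
\[
U_r(J_{d,n}\otimes B)=\tau\Bigl(L\mapsto U\bigl(\End(\C^r\oplus(\C^{rd}\otimes L))\otimes B\bigr)\Bigr).
\]
The bound on the defect follows from Lemma~\ref{lem:count}.

For $B=\C$, this identifies $U_r(\eta)$ with the map of Lemma~\ref{lem:estimate}(ii), with $v=r$ and $m=rd$. Its connectivity is at least $2r\lceil n/(rd)\rceil\ge2n/d$. This bound does not depend on $r$.
\end{proof}

\section{Simple $C^*$-algebras with prescribed unitary groups}

\subsection{Adding a point evaluation}
Call a $C^*$-algebra \emph{admissible} if it is nonzero, separable, unital, subhomogeneous and of finite defect. The next theorem makes a given finite dimensional representation occupy most of every irreducible representation, without changing homotopy groups in a given range.

\begin{theorem}\label{thm:step}
Let $D$ be admissible, let $c\ge1$, and let $\pi\colon D\to M_d$ be a unital representation with $d\ge c$. There are an admissible algebra $\widehat D$ and a unital, injective, $c$-connected $*$-homomorphism $\varphi\colon D\to\widehat D$ with the following property. For every irreducible representation $\rho$ of $\widehat D$,
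\begin{equation}\label{eq:irreps}
\rho\circ\varphi\cong\rho_0\oplus\pi^{\oplus s}
\qquad\text{with}\qquad s\ge1,\quad \dim\rho_0\le\frac{\dim\rho}{d+1}.
\end{equation}
\end{theorem}

\begin{proof}
Choose $n\ge2$ with $2n\ge d(c+\delta(D))$, and put $J=J_{d,n}$. By Theorem~\ref{thm:J}, the map $\id_D\otimes\eta\colon D\to D\otimes J$ is $c$-connected.

\smallskip
\emph{Step 1: the twisted point evaluation.}
Define $\iota\colon M_d\to\End(H)$ by $\iota(b)=0\oplus(b\otimes1_W)$. Each $\iota(b)$ commutes with all $p_y$. Hence
\[
D'=D\otimes J+1_D\otimes\iota(M_d)\ \subset\ C(Y,D\otimes\End(H))
\]
is a unital $C^*$-algebra that contains $D\otimes J$ as an ideal. If $y$ is singular and $b\ne0$, then $(1-p_y)\iota(b)\ne0$. So the sum is direct, and we obtain a split extension
\[
0\to D\otimes J\to D'\xrightarrow{\ q\ }M_d\to0 .
\]
The unital embedding
\[
\theta\colon D\oplus M_d\to D',\qquad\theta(a,b)=a\otimes e+1_D\otimes\iota(b),
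\]
is a map of split extensions. It is $\id_D\otimes\eta$ on the ideals and the identity on the quotients. By (U2), it is $c$-connected.

\smallskip
\emph{Step 2: the definition of $\widehat D$ and $\varphi$.}
Put $h=\dim H=1+dn$ and $Q=M_d\otimes\End(H)\cong M_{dh}$. Let $\gamma\colon M_d\to Q$ be the unital $*$-homomorphism
\[
\gamma(b)=b\otimes e+1_d\otimes\iota(b).
\]
Fix $y_0\in Y$. Define $\alpha,\beta\colon D'\to Q$ by
\[
\alpha(x)=\gamma(q(x)),\qquad\beta(x)=(\pi\otimes\id)(x(y_0)).
\]
Then
\begin{equation}\label{eq:ab}
\alpha\theta(a,b)=b\otimes e+1_d\otimes\iota(b),\qquad
\beta\theta(a,b)=\pi(a)\otimes e+1_d\otimes\iota(b).
\end{equation}
Let
\[
\widehat D=\{(x,f)\in D'\oplus C([0,1],Q): f(0)=\alpha(x),\ f(1)=\beta(x)\}.
\]
This is a pullback along the surjection $C([0,1],Q)\to Q\oplus Q$. It is separable, unital and subhomogeneous. It has finite defect by Theorem~\ref{thm:J} and Lemma~\ref{lem:defect}.

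The two maps in \eqref{eq:ab} agree when $b=\pi(a)$. Therefore
\[
\varphi(a)=\bigl(\theta(a,\pi(a)),\ \gamma(\pi(a))\bigr),
\]
with constant second entry, defines a unital embedding $D\to\widehat D$.

\smallskip
\emph{Step 3: connectivity.}
Let
\[
E=\{(a,b,f)\in D\oplus M_d\oplus C([0,1],Q): f(0)=\alpha\theta(a,b),\ f(1)=\beta\theta(a,b)\}.
\]
Then $\varphi$ factors as $D\to E\to\widehat D$. The second map is induced by $\theta$, so it is $c$-connected by Step~1, (U1) and (P).

The first map splits the projection $E\to D$. The kernel of this projection is the Razak block
\[
E_0=\{(b,f): f(0)=b\otimes e+1_d\otimes\iota(b),\ f(1)=1_d\otimes\iota(b)\}.
\]
By (U2), the map $U_r(D)\to U_r(E)$ is identified with the inclusion of $U_r(D)$ into $U_r(E_0)\times U_r(D)$.

An element of $U_r(E_0)$ is a unitary $u\in U(rd)$ together with a path $w$ in $U(rdh)$ from $u\oplus u^{\oplus dn}$ to $1\oplus u^{\oplus dn}$. Replace $w$ by $w\cdot w(1)^{-1}$. This identifies $U_r(E_0)$ with the homotopy fiber of the standard inclusion $U(rd)\to U(rdh)$, which is $(2rd-1)$-connected. Since $2rd-1\ge c$, the map $D\to E$ is $c$-connected. Hence so is $\varphi$.

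\smallskip
\emph{Step 4: irreducible representations.}
The algebra $\widehat D$ has a composition series with subquotients $C_0((0,1),Q)$, $D\otimes J$ and $M_d$. Accordingly, an irreducible representation $\rho$ is of one of three kinds.

If $\rho$ is evaluation at a point of $(0,1)$, then $\rho\varphi=\gamma\pi\cong\pi^{\oplus h}$. If $\rho$ is the quotient map onto $M_d$, then $\rho\varphi=\pi$.

In the remaining case, $\rho$ extends an irreducible representation of $D\otimes J$. Since $J$ is hereditary in $C(Y,\End(H))$, the representation $\rho$ is the restriction of $\sigma\otimes\ev_y$ to $H_\sigma\otimes p_yH$, for some $y\in Y$ and some irreducible representation $\sigma$ of $D$. Then
\[
\rho\varphi\cong\sigma\oplus\pi^{\oplus(\dim\sigma\cdot\rank y)}.
\]
As $\rank y\ge1$, we obtain \eqref{eq:irreps} in all three cases.
\end{proof}

\subsection{The inductive limit}
Separable recursive subhomogeneous algebras of finite topological dimension are admissible. So the following theorem, with $c=N+1$, contains Theorem~\ref{thm:main}(a).

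\begin{theorem}\label{thm:simple}
Let $D$ be admissible and let $c\ge1$. There are a simple, separable, unital, infinite dimensional ASH algebra $A$ with a unique tracial state and a unital $c$-connected embedding $D\to A$.
\end{theorem}

\begin{proof}
We construct admissible algebras $D=D_0\subset D_1\subset\cdots$, and in each $D_j$ we choose a dense sequence $(a_{j,i})_{i\ge0}$.

Suppose that $D_k$ has been constructed. Since it is subhomogeneous, a finite direct sum of irreducible representations gives a unital $\pi_k\colon D_k\to M_{d_k}$ with
\[
d_k\ge\max\{c,k\},\qquad\|\pi_k(a_{j,i})\|\ge\tfrac12\|a_{j,i}\|\quad\text{for all }i,j\le k.
\]
Let $D_k\subset D_{k+1}$ be the embedding that Theorem~\ref{thm:step} associates to $\pi_k$. Put $A=\varinjlim D_k$. By (U3), the inclusion $D\to A$ is $c$-connected.

Let $0\ne a\in D_j$, and choose $i$ with $\|a-a_{j,i}\|<\|a\|/4$. For $k\ge i,j$ we have $\|\pi_k(a)\|\ge\|a\|/8$. By \eqref{eq:irreps}, no irreducible representation of $D_{k+1}$ vanishes on $a$. So the closed ideal generated by $a$ contains $1$. Every nonzero closed ideal of $A$ meets some $D_j$ nontrivially, hence $A$ is simple.

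Every irreducible representation of $D_{k+1}$ has dimension at least $d_k$. Since $d_k\to\infty$, the algebra $A$ is infinite dimensional.

Each $D_k$ has a tracial state, so $A$ has one by compactness. The extreme tracial states of $D_{k+1}$ are the normalized traces of its irreducible representations. By \eqref{eq:irreps}, every tracial state $t$ of $A$ therefore satisfies
\[
|t(a)-\tr(\pi_k(a))|\le\frac{2\|a\|}{d_k+1}\qquad\text{for }a\in D_k,
\]
where $\tr$ is the normalized trace. Letting $k\to\infty$ shows that $t$ is unique.
\end{proof}

\subsection{Applications}
To prove Theorem~\ref{thm:main}(b), we first realize the given groups by a subhomogeneous algebra.

\begin{lemma}\label{lem:model}
Let $G_0,\dots,G_N$ be countable abelian groups. There is a separable subhomogeneous algebra $I$ of finite defect with $K_*(I)=0$ and $\pi_kU(I)\cong G_k$ for $0\le k\le N$.
\end{lemma}

\begin{proof}
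Put $p=N+4$ and $s=2p-2$. Let
\[
C=\{f\in C([0,1],M_p): f(0)\in M_{p-1}\oplus0,\ f(1)=0\}.
\]
By Lemma~\ref{lem:defect}, $\delta(C)\le1$. For every $B$, the algebra $B\otimes C$ is the mapping cone of the corner inclusion $M_{p-1}(B)\to M_p(B)$, so $K_*(B\otimes C)=0$. The group $U(C)$ is the homotopy fiber of $U(p-1)\to U(p)$. Hence $U(C)\simeq\Omega S^{s+1}$.

By attaching cells for generators and relations, choose a CW-spectrum $E$ with countably many cells, all in dimensions $0,\dots,N+1$, such that $\pi_kE\cong G_k$ for $0\le k\le N$. Write $E$ as an increasing union of finite subspectra $E_i$, and let $E_i^\vee$ be their Spanier--Whitehead duals.

The spectra $\Sigma^sE_i^\vee$ have cells in dimensions $s-N-1,\dots,s$. Since $s=2N+6$, the Freudenthal suspension theorem gives $\Sigma^sE_i^\vee\simeq\Sigma^\infty X_i$, where $X_i$ is a finite pointed complex that is a suspension and has its cells in these dimensions. The same theorem shows that the duals of the inclusions $E_i\to E_{i+1}$ are induced by pointed maps $X_{i+1}\to X_i$.

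Let $X=\varprojlim X_i$, and put
\[
I_i=C_0(X_i\setminus *)\otimes C,\qquad I=\varinjlim I_i=C_0(X\setminus *)\otimes C .
\]
Then $I$ is separable and subhomogeneous, and $K_*(I)=0$. Lemma~\ref{lem:defect} gives $\delta(I)\le s+1$. For $0\le k\le N$ we have, naturally in $i$,
\[
\pi_kU(I_i)=[\Sigma^kX_i,U(C)]\cong[\Sigma^{k+1}X_i,S^{s+1}]\cong\pi_kE_i .
\]
The last isomorphism holds because $\dim\Sigma^{k+1}X_i\le s+N+1\le2s$, which is in the stable range. These are isomorphisms of groups also for $k=0$. Indeed, $X_i$ is a suspension, so the group structures agree by the Eckmann--Hilton argument. By (U3) we conclude that $\pi_kU(I)\cong\pi_kE\cong G_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $I$ be as in Lemma~\ref{lem:model}. Then $D=I^+$ is admissible, and $U(D)=\T\times U(I)$. Apply Theorem~\ref{thm:simple} with $c=N+1$. The formula for $\pi_kU(A)$ follows at once.

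The map $U(D)\to U(A)$ is a map of principal $\T$-bundles covering $U(I)\to PU(A)$. These two maps therefore have the same homotopy fibers. So $\pi_kPU(A)\cong G_k$ for $k\le N$.

Since $c\ge2$, we have $K_0(A)=\Z[1]\cong\Z$ and $K_1(A)=0$. The unique trace sends $[1]$ to $1$, so the positive cone of $K_0(A)$ is $\Z_{\ge0}[1]$. This is the Elliott invariant of $\mathcal Z$.
\end{proof}

In particular, ordinary cohomology in any degree and unstable vector bundles both have models in terms of simple nuclear algebras.

\begin{corollary}
Let $N\ge m\ge1$ and let $G$ be a countable abelian group. There are simple, separable, unital, infinite dimensional nuclear $C^*$-algebras $A$ and $B$ such that the following hold for every CW-complex $X$ of dimension at most $N$.
\begin{enumerate}[{\rm(i)}]
\item Principal $PU(A)$-bundles over $X$ are classified by $H^m(X;G)$.
\item For every $r$, the assignment $V\mapsto V\otimes B$ is a bijection on isomorphism classes, from complex vector bundles of rank $r$ over $X$ to locally trivial bundles of Hilbert $B$-modules with fiber $B^r$.
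\end{enumerate}
\end{corollary}

\begin{proof}
For (i), apply Theorem~\ref{thm:main}(b) with $G_{m-1}=G$ and all other groups zero. The Postnikov map $BPU(A)\to K(G,m)$ is then $(N+2)$-connected.

For (ii), apply Theorem~\ref{thm:simple} with $D=\C$ and $c=N$. The maps of classifying spaces induced by $U(r)\to U_r(B)$ are then $(N+1)$-connected.
\end{proof}

It remains to prove Theorem~\ref{thm:main}(c). By Bott's computation \cite{Bot}, $\pi_{2r}U(r)\cong\Z/r!$. So it suffices to show the following.

\begin{theorem}
Let $A$ be a separable unital ASH algebra without one-dimensional representations. Then $\pi_{2r}U(r)\to\pi_{2r}U_r(A)$ is zero for all sufficiently large $r$.
\end{theorem}

\begin{proof}
By \cite{NW} and \cite{Phi}, $A$ is a unital inductive limit of separable recursive subhomogeneous algebras of finite topological dimension. An inverse limit of nonempty compact character spaces is nonempty, so one of these algebras, say $D$, has no character. All matrix sizes $n_i$ in a decomposition of $D$ are then at least $2$.

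Tensor the corner inclusion $M_r\to\K$ with $C(X_i,M_{n_i})$ or with $C(X_i',M_{n_i})$. By Lemma~\ref{lem:defect}(v), the resulting map is $(4r-\dim X_i)$-connected. By (U1) and (P), there is a constant $b$, independent of $r$, such that $U_r(D)\to U(\K\otimes D)$ is $(4r-b)$-connected.

For $2r>b$, the map $\pi_{2r}U_r(D)\to\pi_{2r}U(\K\otimes D)$ is therefore injective. The composite $\pi_{2r}U(r)\to\pi_{2r}U(\K\otimes D)$ factors through $\pi_{2r}U(\K)=0$. Hence $\pi_{2r}U(r)$ maps to zero in $\pi_{2r}U_r(D)$, and so also in $\pi_{2r}U_r(A)$.
\end{proof}

\end{document}
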